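\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amssymb}

\title{Random Cayley graphs and uniform convexity: \\ The vector-valued Alon-Roichman theorem fails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Code}{\mathcal{C}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\maketitle

\begin{abstract}
By the Alon-Roichman theorem, $O(\log |G|)$ random elements of a finite group $G$ generate an expander. We show that this fails when expansion is tested on functions with values in a uniformly convex Banach space. In a single such space, the Poincar\'e constant of a random Cayley graph of any large finite abelian group $G$ is at least $(\log |G|)^{\alpha}$ with high probability, even if $\exp((\log |G|)^{\alpha})$ generators are allowed. We also obtain bi-H\"older embeddings of the Khot-Naor quotients of the discrete cube into this space. In particular, the heat smoothing inequality conjectured by Mendel and Naor fails for the code-invariant functions to which they apply it.
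\end{abstract}

\section{Introduction}
\label{Section-Introduction}

A graph is an expander when the global oscillation of any function on its vertices is controlled by its oscillation along the edges. This Poincar\'e inequality makes sense for functions with values in a Banach space $X$, and its validity then depends on the geometry of $X$. Graphs which satisfy it for every uniformly convex space were constructed by Lafforgue \cite{L} and by Mendel and Naor \cite{MN}. In this paper we ask whether the simplest source of expanding Cayley graphs, a random choice of generators, has the same strength.

Alon and Roichman \cite{AR} proved that $C \log |G|$ independent uniform elements of a finite group $G$ generate an expander with high probability. Their conclusion passes to $L^p$-valued functions by Matou\v{s}ek's extrapolation \cite{M}, and to subspaces of quotients of $\theta$-Hilbertian spaces by interpolation \cite{P2}. These arguments deduce the vector-valued inequality from the scalar one. Concentration inequalities in uniformly smooth spaces were applied to these graphs by Naor \cite{N}. None of this decides whether the theorem holds for an arbitrary uniformly convex space.

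The group $\F_2^m$ is the basic case. Its random Cayley graphs are quotients of the cube $\F_2^N$ by linear codes, studied by Khot and Naor \cite{KN}, and they are the starting point of the construction in \cite{MN}. Using Pisier's theorem on holomorphic semigroups \cite{P1}, Mendel and Naor showed that about $N^{1-\varepsilon}$ steps of the random walk on such a quotient give expansion with respect to a $K$-convex space. Their heat smoothing conjecture, see also \cite{EI}, would reduce this to a single step. It would therefore give the Alon-Roichman theorem for $\F_2^m$ with values in every uniformly convex space.

We prove that the answer is negative for all finite abelian groups. Theorem \ref{Random} provides a uniformly convex space $X$ and $\alpha > 0$ for which the $X$-valued Poincar\'e constant of a random Cayley graph of $G$ is, with high probability, at least $(\log |G|)^{\alpha}$. The number of generators may be as large as $\exp((\log |G|)^{\alpha})$. Before renorming, $X$ satisfies the parallelogram law up to any prescribed factor $K > 1$. Theorem \ref{Codes} is a deterministic version for quotients of the cube. It shows that a power of $N$ cannot be avoided in the number of steps used in \cite{MN}.

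The proof has three parts. First we construct a kernel on the group which is positive definite on all subsets of moderate size. The random deletion used for this is in the spirit of the local embeddings of Charikar, Makarychev and Makarychev \cite{CMM}. Next we use complex Gaussian exponentials to represent a rapidly decreasing function of this kernel in $L^q$, again on subsets of moderate size. The angle which appears is the one familiar from the Hermite semigroup, see Weissler \cite{W}. Finally we glue the local norms by a sum with geometric weights, a device reminiscent of \cite{DFJP} and of Rubio de Francia's iteration. The rapid decay makes the sets which are too large for the local construction harmless.

Beyond elementary probability and complex analysis, we only use the facts collected in remark \ref{Facts}. Banach spaces are complex, and they may be regarded as real without any change in the statements. Logarithms are natural.

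\section{Locally positive definite kernels}
\label{Section-Kernels}

We start with the two constants which appear in our results. Averages over finite sets are always uniform.

\begin{definition}
\emph{Let $G$ be a finite abelian group, $g = (g_1, \ldots, g_N) \in G^N$ and $X$ a Banach space. The \emph{Poincar\'e constant} $\gamma(G,g;X)$ is the least $\gamma \in [0,\infty]$ such that every $f: G \to X$ satisfies
$$\E_{x,y \in G} \|f(x) - f(y)\|^2 \le \gamma \ \E_{x \in G} \, \E_{1 \le i \le N} \|f(x + g_i) - f(x)\|^2.$$
The \emph{von Neumann-Jordan constant} $\mathrm{NJ}(X)$ is the least $K$ such that
$$\|v + v'\|^2 + \|v - v'\|^2 \le 2K \big( \|v\|^2 + \|v'\|^2 \big) \qquad (v,v' \in X).$$}
\end{definition}

\begin{remark} \label{Facts}
\emph{The following properties are classical.
\begin{itemize}
\item[$(a)$] The bound $\mathrm{NJ} \le K$ passes to subspaces and to $\ell^2$-sums. It also passes to duals, since $(v,v') \mapsto (v+v',v-v')$ is given by a symmetric matrix.
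\item[$(b)$] $\mathrm{NJ}(L^q) \le 2^{1-2/q}$ for $2 \le q < \infty$, by Clarkson \cite{C}.
\item[$(c)$] If $\mathrm{NJ}(X) < 2$, then $X$ is uniformly non-square. By the theorems of James \cite{J} and Enflo \cite{E}, it has an equivalent uniformly convex norm.
\end{itemize}}
\end{remark}

Let $n \ge 2$, let $Q$ be a finite abelian group with $nQ = 0$ and let $g \in Q^N$. We consider the homomorphism
$$\pi: \Z_n^N \longrightarrow Q, \qquad \pi(z) = \sum_{i=1}^N z_i g_i.$$
Given $z \in \Z_n^N$, let $w(z) = |\supp z|$ and let $|z|_{\infty}$ be the largest distance from a coordinate of $z$ to $0$ in the cycle $\Z_n$. Both quantities are subadditive. For integers $t \ge 0$ and $L \ge 1$ we put
$$D(t,L) = \big\{ z \in \Z_n^N : \ w(z) \le t, \ |z|_{\infty} \le L \big\}.$$
An element of $D(t,L)$ is a sum of $t$ terms $k e_i$ with $|k| \le L$, so that
\begin{equation} \label{Count}
|D(t,L)| \le (3NL)^t.
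\end{equation}

\begin{definition} \label{Free}
\emph{Given integers $\Lambda, M \ge 2$, set
$$t = \lceil \Lambda \log (8 M^3 \Lambda) \rceil \qquad \mbox{and} \qquad L = 4M\Lambda.$$
We say that $g$ is \emph{$(\Lambda,M)$-free} if $\pi$ is injective on $D(2t,L)$.}
\end{definition}

Until the end of section \ref{Section-Gaussian} we assume that $g$ is $(\Lambda,M)$-free. Let $A$ be the image of $\{0,1,\ldots,\Lambda-1\}$ in $\Z_n$, and let
$$h(z) = \prod_{i=1}^N \frac{|A \cap (A + z_i)|}{|A|}.$$
This function is even and positive definite on $\Z_n^N$, and its values lie in $[0,1]$. It vanishes when $|z|_{\infty} \ge \Lambda$, and $h(e_i) \ge 1 - 1/\Lambda$. We define $\kappa: Q \to [0,1]$ by
$$\kappa(u) = e^{-w(z)/\Lambda} \, h(z) \qquad \mbox{if} \ u = \pi(z) \ \mbox{with} \ z \in D(t,\Lambda),$$
and by $\kappa(u) = 0$ if there is no such $z$.

\begin{lemma} \label{Positive}
If $S \subset Q$ and $|S| \le 2M$, then the matrix
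$$\big( \Lambda \kappa(x-y) + \delta_{xy} \big)_{x,y \in S}$$
is positive semidefinite.
\end{lemma}

\emph{Proof}. Let $I$ be a random subset of $\{1, \ldots, N\}$ which contains each index independently with probability $e^{-1/\Lambda}$. We join $x,y \in S$ by an edge if $x - y = \pi(z)$ for some $z \in D(t,\Lambda)$ supported in $I$. In that case we put $H_I(x,y) = h(z)$, and otherwise $H_I(x,y) = 0$. Then $\E H_I(x,y) = \kappa(x-y)$.

Call $I$ \emph{bad} if there are $x,y \in S$ and $z \in D(2t,L)$ such that
$$\pi(z) = x - y, \qquad w(z) > t \qquad \mbox{and} \qquad \supp z \subset I.$$
Each pair $(x,y)$ determines at most one $z \in D(2t,L)$, independently of $I$. Hence $I$ is bad with probability at most $(2M)^2 e^{-t/\Lambda}$.

Assume that $I$ is not bad. We claim that, if $x$ and $y$ are connected by a path of $j \le 2M$ edges, then $x - y = \pi(z)$ for some $z \in D(t,j\Lambda)$ supported in $I$. This follows by induction on $j$. Indeed, adding one edge produces an element of $D(2t,(j+1)\Lambda)$ supported in $I$, and its weight is at most $t$ because $I$ is not bad.

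Thus, for $x,y$ in the same connected component, there is a unique $z(x,y) \in D(t,2M\Lambda)$ with image $x-y$, and it is supported in $I$. If $o$ is a fixed point of that component, injectivity on $D(2t,L)$ gives
$$z(x,y) = z(x,o) - z(y,o).$$
Moreover, $H_I(x,y) = h(z(x,y))$. This is the definition when $|z(x,y)|_{\infty} \le \Lambda$. Otherwise both sides vanish, since no element of $D(t,\Lambda)$ has image $x-y$. Consequently $H_I$ is block diagonal with positive semidefinite blocks.

When $I$ is bad, we only use that $H_I$ has operator norm at most $2M$. Averaging over $I$, we find that the least eigenvalue of $(\kappa(x-y))_{x,y \in S}$ is at least $-(2M)^3 e^{-t/\Lambda} \ge -1/\Lambda$. $\blacksquare$

\

Now we introduce a scale. Given an integer $1 \le R \le \Lambda$, let
\begin{equation} \label{Psi}
V = \frac{\Lambda+1}{R} \qquad \mbox{and} \qquad \psi(u) = V - \frac{\Lambda \kappa(u) + \delta_{u0}}{R}.
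\end{equation}
Then $\psi$ is even and non-negative, and $\psi(0) = 0$. By lemma \ref{Positive}, $V - \psi(x-y)$ is a covariance matrix on any set of at most $2M$ points.

Let us write $|u| = \min(w(z),\Lambda)$ if $u = \pi(z)$ with $z \in D(t,\Lambda)$, and $|u| = \Lambda$ otherwise. Since $\kappa(g_i) \ge 1 - 2/\Lambda$ and $1 - e^{-\tau} \ge \frac12 \min(\tau,1)$ for $\tau \ge 0$, we have
\begin{equation} \label{Bounds}
\psi(g_i) \le \frac{3}{R} \qquad \mbox{and} \qquad \psi(u) \ge \frac{|u|}{2R}.
\end{equation}

\section{The Gaussian representation}
\label{Section-Gaussian}

For the rest of the paper we fix $1 < K < 2$. We choose $q > 2$ and $b$ such that
$$K_0 = 2^{1-2/q} < K \qquad \mbox{and} \qquad 1 < b < \frac{\pi}{\pi - 2\theta}, \quad \mbox{where} \quad \theta = \arcsin \Big( 1 - \frac2q \Big).$$
The conjugate exponents are denoted by $q'$ and $b'$. The letters $c, C$ stand for positive constants which depend only on $K$, $q$ and $b$. Finally, let
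$$\Sigma = \big\{ r e^{ij\theta} : \ r > 0, \ j \in \{-1,0,1\} \big\}.$$

The function $e^{-\tau^b}$ decreases faster than any exponential. It is not a mixture of real exponentials, but it is a mixture of complex ones.

\begin{lemma} \label{Laplace}
There is a finite complex measure $\nu$ on $\Sigma$ such that
$$\int_{\Sigma} |\lambda|^{q'/2} \, d|\nu|(\lambda) < \infty \qquad \mbox{and} \qquad e^{-\tau^b} = \int_{\Sigma} e^{-\lambda \tau} \, d\nu(\lambda) \quad (\tau \ge 0).$$
\end{lemma}

\emph{Proof}. Choose $\sigma$ with $\pi/2 - \theta < \sigma < \pi/(2b)$. The function $F(\zeta) = e^{-\zeta^b} - e^{-\zeta}$ satisfies $|F(\zeta)| \le C |\zeta| e^{-c|\zeta|}$ on the sector $|\arg \zeta| \le \sigma$. With all rays oriented away from the origin, Cauchy's formula gives
$$F(\tau) = \sum_{\pm} \frac{\pm 1}{2\pi i} \int_{e^{\pm i\sigma} \R_+} \frac{F(\zeta)}{\tau - \zeta} \, d\zeta \qquad (\tau > 0).$$
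If $\arg \zeta = \pm \sigma$ and $\arg \lambda = \pm \theta$, with the same sign, then $\mathrm{Re}(\lambda \zeta) \le -c |\lambda| |\zeta|$ because $\pi/2 < \sigma + \theta < \pi$. In particular
$$\frac{1}{\tau - \zeta} = \int_{e^{\pm i\theta} \R_+} e^{-\lambda (\tau - \zeta)} \, d\lambda.$$
By Fubini's theorem,
$$F(\tau) = \sum_{\pm} \int_{e^{\pm i\theta} \R_+} e^{-\lambda \tau} F_{\pm}(\lambda) \, d\lambda, \qquad F_{\pm}(\lambda) = \frac{\pm 1}{2\pi i} \int_{e^{\pm i\sigma} \R_+} F(\zeta) e^{\lambda \zeta} \, d\zeta,$$
where $|F_{\pm}(\lambda)| \le C (1 + |\lambda|)^{-2}$. The identity extends to $\tau = 0$ by dominated convergence. We obtain $\nu$ by adding a unit mass at $\lambda = 1$ to these two densities. The moment condition holds since $q' < 2$. $\blacksquare$

\

Given $S \subset Q$ with $|S| \le 2M$, let $(W_x)_{x \in S}$ be a centered real Gaussian vector with covariance $V - \psi(x-y)$. For $a > 0$ and $j \in \{-1,0,1\}$ we set
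$$\beta_1 = \frac{a}{q} + \frac{ija}{\sqrt{qq'}}, \qquad \beta_2 = \frac{a}{q'} - \frac{ija}{\sqrt{qq'}} \qquad \mbox{and} \qquad \lambda = \beta_1 \beta_2.$$
If $j = 0$, then $\lambda = a^2/(qq')$. If $j = \pm 1$, then
$$\lambda = \frac{a^2}{\sqrt{qq'}} \Big( \frac{2}{\sqrt{qq'}} \pm i \Big( 1 - \frac2q \Big) \Big) = \frac{a^2}{\sqrt{qq'}} \, e^{\pm i\theta}.$$
Thus each $\lambda \in \Sigma$ comes from exactly one pair $(a,j)$, and $a + |\beta_2| \le C|\lambda|^{1/2}$. We define
$$\varphi_s^{\lambda} = \exp \Big( \beta_1 W_s - \frac{a^2 V}{2q} \Big) \qquad \mbox{and} \qquad \xi_x^{\lambda} = \exp \Big( \beta_2 W_x - \frac{a^2 V}{2q'} \Big).$$

\begin{lemma} \label{Exponentials}
The following assertions hold for $\lambda \in \Sigma$ and $x,y,s \in S$:
\begin{itemize}
\item[$1.$] $\|\varphi_s^{\lambda}\|_q = \|\xi_x^{\lambda}\|_{q'} = 1$.
\item[$2.$] $\E \, \varphi_s^{\lambda} \xi_x^{\lambda} = e^{-\lambda \psi(x-s)}$.
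\item[$3.$] $\|\xi_x^{\lambda} - \xi_y^{\lambda}\|_{q'} \le C \big( |\lambda| \, \psi(x-y) \big)^{1/2}$.
\end{itemize}
\end{lemma}

\emph{Proof}. Both $|\varphi_x^{\lambda}|^q$ and $|\xi_x^{\lambda}|^{q'}$ are equal to the probability density $\exp(aW_x - a^2V/2)$, which proves the first assertion. For the second one, the expectation is
$$\exp \Big( \frac{(\beta_1 + \beta_2)^2 V}{2} - \beta_1 \beta_2 \, \psi(x-s) - \frac{a^2 V}{2} \Big),$$
and $\beta_1 + \beta_2 = a$.

For the third one, put $\varepsilon = |\lambda| \psi(x-y)$. By the first assertion we may assume $\varepsilon \le 1$. We have $\xi_x^{\lambda} - \xi_y^{\lambda} = \xi_x^{\lambda} (1 - e^{\beta_2 Z})$ with $Z = W_y - W_x$. Under the probability with density $|\xi_x^{\lambda}|^{q'}$, the variable $Z$ is Gaussian with mean $-a\psi(x-y)$ and variance $2\psi(x-y)$. Under that probability, therefore, $|\beta_2 Z| \le C \sqrt{\varepsilon} \, (1 + |Z_0|)$ for a standard Gaussian variable $Z_0$. The estimate follows from $|1 - e^{\zeta}| \le |\zeta| e^{|\zeta|}$. $\blacksquare$

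\

To each $x \in Q$ we associate the vector $v_x \in \C^Q$ given by
$$v_x(s) = \exp \big( - \psi(x-s)^b \big).$$
The next result measures these vectors on small sets of coordinates. We write $\|\cdot\|_2$ for the Euclidean norm of $\C^Q$ with respect to counting measure.

\begin{proposition} \label{Local}
There are seminorms $|\cdot|_S$ on $\C^Q$, indexed by the subsets $S \subset Q$ with $|S| \le M$, such that:
\begin{itemize}
\item[$1.$] $|v|_S \le |v|_{S'} \le \|v\|_2$ whenever $S \subset S'$.
\item[$2.$] $|v+v'|_S^2 + |v-v'|_S^2 \le 2K_0 \big( |v|_S^2 + |v'|_S^2 \big)$.
\item[$3.$] $|v|_{\{s\}} \ge c \, |v(s)|$.
\item[$4.$] $|v_x - v_y|_S \le C \, \psi(x-y)^{1/2}$ for all $x,y \in Q$.
\end{itemize}
\end{proposition}

\emph{Proof}. Let $\mu \in \C^Q$ be supported in a set of at most $2M$ points. Using the Gaussian vector on that set, we define
$$\|\mu\|_*^2 = \Big( \int_{\Sigma} \E \Big| \sum_s \mu(s) \varphi_s^{\lambda} \Big|^q d|\nu|(\lambda) \Big)^{2/q} + \|\mu\|_2^2.$$
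The value does not depend on the chosen set, because the law of $(W_s)_{s \in \supp \mu}$ is determined by its covariance. Now let
$$|v|_S = \sup \Big\{ \Big| \sum_s \mu(s) v(s) \Big| : \ \supp \mu \subset S, \ \|\mu\|_* \le 1 \Big\}.$$
Property 1 is immediate. The space $(\C^S, \|\cdot\|_*)$ is isometric to a subspace of $L^q \oplus_2 \ell^2$, so property 2 follows from remark \ref{Facts}. Property 3 holds because the unit vector at $s$ has squared norm $|\nu|(\Sigma)^{2/q} + 1$.

To prove property 4 we use the Gaussian vector on $S \cup \{x,y\}$, which has at most $2M$ points. If $\mu$ is supported in $S$, lemmas \ref{Laplace} and \ref{Exponentials} give
$$\sum_s \mu(s) \big( v_x(s) - v_y(s) \big) = \int_{\Sigma} \E \Big[ \Big( \sum_s \mu(s) \varphi_s^{\lambda} \Big) \big( \xi_x^{\lambda} - \xi_y^{\lambda} \big) \Big] d\nu(\lambda).$$
By H\"older's inequality, the modulus of this expression is at most
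$$C \, \|\mu\|_* \, \psi(x-y)^{1/2} \Big( \int_{\Sigma} |\lambda|^{q'/2} d|\nu|(\lambda) \Big)^{1/q'},$$
and the last integral is finite. $\blacksquare$

\section{Gluing the local norms}
\label{Section-Gluing}

Let $\vartheta = K_0 / K \in (0,1)$ and assume that $M = 2^J$ with $J \ge 1$. We put
$$p_j(v) = \max_{|S| \le 2^j} |v|_S \quad (0 \le j < J) \qquad \mbox{and} \qquad p_j(v) = \|v\|_2 \quad (j \ge J).$$
Let $E$ be the space $\C^Q$ equipped with the norm
\begin{equation} \label{Norm}
\|v\|_E = \Big( \sum_{j=0}^{\infty} \vartheta^j p_j(v)^2 \Big)^{1/2}.
\end{equation}

\begin{lemma} \label{Gluing}
We have $\mathrm{NJ}(E) \le K$.
\end{lemma}

\emph{Proof}. It suffices to show that
\begin{equation} \label{Shift}
p_j(v+v')^2 + p_j(v-v')^2 \le 2K_0 \big( p_{j+1}(v)^2 + p_{j+1}(v')^2 \big)
\end{equation}
for all $j \ge 0$. Indeed, multiplying by $\vartheta^j$ and summing gives the constant $K_0/\vartheta = K$.

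For $j \ge J$, inequality (\ref{Shift}) follows from the parallelogram law. For $j < J$, take two sets at which the maxima on the left are attained, and let $S$ be their union. Then $|S| \le 2^{j+1} \le M$. By properties 1 and 2 in proposition \ref{Local}, the left side of (\ref{Shift}) is at most $2K_0 (|v|_S^2 + |v'|_S^2)$. Finally, $|\cdot|_S \le p_{j+1}$, by definition if $j + 1 < J$ and by property 1 if $j + 1 = J$. $\blacksquare$

\

The terms with $j \ge J$ in (\ref{Norm}) have very small weight, and we now choose $J$ so that they do not affect the vectors $v_x$. The inequality $b > 1$ is what allows a moderate value of $J$.

\begin{proposition} \label{Embedding}
Let $R \ge 1$ and $\Lambda \ge 2R \max(1,\log |Q|)^{1/b}$ be integers, and set
$$T = 2R \log(3N\Lambda), \qquad J = \Big\lceil \frac{2 T^{b'}}{\log (1/\vartheta)} \Big\rceil \qquad \mbox{and} \qquad M = 2^J.$$
If $g$ is $(\Lambda,M)$-free, then the following assertions hold:
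\begin{itemize}
\item[$1.$] $\|v_{x+g_i} - v_x\|_E \le C R^{-1/2}$ for all $x \in Q$ and $1 \le i \le N$.
\item[$2.$] $\|v_x - v_y\|_E \ge c$ whenever $x - y \notin \pi(D(R-1,\Lambda))$.
\end{itemize}
\end{proposition}

\emph{Proof}. All the vectors $v_x$ have the same Euclidean norm. By (\ref{Count}), at most $(3N\Lambda)^d$ elements of $Q$ satisfy $|u| = d < \Lambda$. Hence (\ref{Bounds}) gives
$$\|v_x\|_2^2 \le |Q| \, e^{-2(\Lambda/2R)^b} + \sum_{d \ge 0} (3N\Lambda)^d e^{-2(d/2R)^b}.$$
The first term is at most $1$. For the second one, Young's inequality yields
$$d \log(3N\Lambda) = \frac{d}{2R} \, T \le \Big( \frac{d}{2R} \Big)^b + T^{b'}.$$
Since $\sum_{d \ge 0} e^{-(d/2R)^b} \le 3R$, we obtain $\|v_x\|_2^2 \le 4R \, e^{T^{b'}}$. Using $T^{b'} \ge 2R$, we get
$$\vartheta^J \|v_x\|_2^2 \le 4R \, e^{-T^{b'}} \le \frac4R.$$
This controls the terms with $j \ge J$ in (\ref{Norm}). The remaining terms are controlled by property 4 in proposition \ref{Local} and by (\ref{Bounds}). Altogether,
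$$\|v_{x+g_i} - v_x\|_E^2 \le \frac{1}{1 - \vartheta} \Big( C \psi(g_i) + \frac{16}{R} \Big) \le \frac{C}{R}.$$

If $x - y \notin \pi(D(R-1,\Lambda))$, then $|x-y| \ge R$ and so $\psi(x-y) \ge 1/2$. Property 3 in proposition \ref{Local} gives
$$\|v_x - v_y\|_E \ge c \, |v_x(x) - v_y(x)| \ge c \, \big( 1 - e^{-2^{-b}} \big),$$
which is the second assertion. $\blacksquare$

\begin{remark} \label{Size}
\emph{With these choices, the parameters in definition \ref{Free} satisfy
$$t \le C \Lambda T^{b'} \qquad \mbox{and} \qquad \log (6NL) \le C T^{b'}.$$
This follows from $\log M \le C T^{b'}$ and $\log (N\Lambda) \le T$.}
\end{remark}

\begin{definition} \label{Space}
\emph{Up to isomorphism, there are countably many data $(Q,n,g,R,\Lambda)$ to which proposition \ref{Embedding} applies. We denote by $X_K$ the $\ell^2$-sum of the corresponding spaces $E$.}
\end{definition}

By lemma \ref{Gluing} and remark \ref{Facts}, the separable space $X_K$ satisfies $\mathrm{NJ}(X_K) \le K$ and has an equivalent uniformly convex norm.

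\section{Random generators and linear codes}
\label{Section-Random}

It remains to find families of generators which are free in the sense of definition \ref{Free}. We begin with random ones.

\begin{theorem} \label{Random}
Let $1 < K < 2$ and let $X$ be the space $X_K$, with its original norm or with a fixed equivalent uniformly convex norm. There is $\alpha > 0$ with the following property. Let $G$ be a finite abelian group of sufficiently large order, and let
$$1 \le N \le \exp \big( (\log |G|)^{\alpha} \big).$$
If $g_1, \ldots, g_N$ are independent uniform elements of $G$, then
$$\gamma(G,g;X) \ge (\log |G|)^{\alpha}$$
with probability at least $1 - \exp(-\sqrt{\log |G|})$.
\end{theorem}

\emph{Proof}. Put $\ell = \log |G|$ and $\alpha = 1/(12 \, b'^2)$. We first pass to a suitable quotient. Write $G = \Z_{n_1} \times \cdots \times \Z_{n_k}$ with $2 \le n_k \mid \cdots \mid n_1$, so that $k \le 2\ell$. Choose $r$ which maximizes $m = r \log n_r$, and let $n = n_r$. Then $Q = \Z_n^r$ is a quotient of $G$, and
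$$\ell = \sum_{j=1}^k \log n_j \le m \sum_{j=1}^k \frac1j \le m \, (1 + \log 2\ell).$$
The images of $g_1, \ldots, g_N$ are independent and uniform in $Q$, and we keep the same notation for them. Composition with the quotient map shows that the Poincar\'e constant of $G$ is at least that of $Q$.

We apply proposition \ref{Embedding} with
$$R = \lceil \ell^{2\alpha} \rceil \qquad \mbox{and} \qquad \Lambda = \lceil 2R \, \ell^{1/b} \rceil.$$
Then $T \le C \ell^{3\alpha}$. If $U = \ell^{3\alpha b'} = \ell^{1/(4b')}$, remark \ref{Size} gives
\begin{equation} \label{Exponents}
\log(6NL) \le CU \qquad \mbox{and} \qquad t \, U^2 \le C \ell^{2\alpha + 1/b} \, U^3 \le C \ell^{1 - 1/(12b')}.
\end{equation}

If $g$ is not $(\Lambda,M)$-free, then $\pi(z) = 0$ for some non-zero $z \in D(4t,2L)$. Fix such a vector $z$. It has a non-zero coordinate $z_i$, which is represented by an integer $k_0$ with $|k_0| \le 2L$. The element $k_0 g_i$ is independent of the other summands of $\pi(z)$. It is uniformly distributed on a subgroup of order
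$$\Big( \frac{n}{\gcd(k_0,n)} \Big)^r \ge \max \Big( 2, \frac{n}{2L} \Big)^r.$$
If $n \ge (2L)^2$, this order is at least $e^{m/2}$. Otherwise $r \ge m/(2 \log 2L)$, and we use the bound $2^r$. In both cases, $\pi(z) = 0$ has probability at most $e^{-cm/U}$. By (\ref{Count}) and (\ref{Exponents}), the probability that $g$ is not free is at most
$$(6NL)^{4t} \, e^{-cm/U} \le \exp \Big( \frac{C t \, U^2 - cm}{U} \Big) \le e^{-\sqrt{\ell}}$$
for large $\ell$. Here we have used that $t \, U^2 = o(m)$ and $U \le \ell^{1/4}$.

Assume now that $g$ is free. The set $\pi(D(R-1,\Lambda))$ has at most $(3N\Lambda)^R \le e^T \le |Q|/2$ elements. Thus the map $x \mapsto v_x$ separates at least half of the pairs by a distance $c$, while it sends every edge to a segment of length at most $CR^{-1/2}$. We conclude that $\gamma(Q,g;X_K) \ge c \, \ell^{2\alpha}$. A change to an equivalent norm only affects the constant, and the result follows for large $\ell$. $\blacksquare$

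\begin{remark}
\emph{The range of $N$ includes $N = C \log |G|$ for any fixed $C$. If $C$ is large enough, the same graphs are expanders with high probability by \cite{AR}, and their Poincar\'e constants are bounded for each $L^p$ with $1 \le p < \infty$.}
\end{remark}

For $n = 2$, the set $D(t,L)$ is a Hamming ball and freeness becomes a condition on the minimum weight of $\ker \pi$. This gives a deterministic result which controls all the distances.

\begin{theorem} \label{Codes}
Let $\eta = 1/(9 \, b'^2)$ and $0 < \delta < 1$. Let $N$ be large enough in terms of $K$ and $\delta$, and let $\Code \subset \F_2^N$ be a subspace whose non-zero elements have weight at least $\delta N$. If $d$ denotes the quotient Hamming metric on $Q = \F_2^N / \Code$, there is a map $f: Q \to X_K$ such that
$$c \, d(x,y)^{\eta} \le \|f(x) - f(y)\| \le d(x,y) \qquad (x,y \in Q).$$
\end{theorem}

\emph{Proof}. Let $g_i$ be the image of $e_i$ in $Q$, so that $d$ is the associated word metric. For each power of two $1 \le R \le N^{3\eta}$ we take $\Lambda = \lceil 2RN^{1/b} \rceil$. By remark \ref{Size},
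$$t \le C R N^{1/b} (R \log N)^{b'} \le C N^{1 - 1/(3b')} (\log N)^{b'}.$$
Therefore $4t < \delta N$ for large $N$, and $g$ is $(\Lambda,M)$-free. Let $x \mapsto v_x^R$ be the map given by proposition \ref{Embedding}, and define
$$f(x) = c_0 \, \big( R^{1/3} v_x^R \big)_R \in X_K.$$
The square of the length of the image of an edge is at most $C c_0^2 \sum_R R^{-1/3}$. Hence $f$ is $1$-Lipschitz for a suitable constant $c_0 > 0$.

Given $x \neq y$, let $R$ be the largest power of two not exceeding $d(x,y)^{3\eta}$. Since $d(x,y) \le N$, this is one of the scales above. Since $d(x,y) \ge R$, we have $x - y \notin \pi(D(R-1,\Lambda))$. The corresponding coordinate of $f$ gives $\|f(x) - f(y)\| \ge c R^{1/3} \ge c \, d(x,y)^{\eta}$, with a new value of $c$. $\blacksquare$

\

Let $\Delta F = \frac12 \sum_{i=1}^N (F - F(\cdot + e_i))$ be the Laplacian on $\F_2^N$. Suppose that $F$ takes values in a $K$-convex space, in particular a uniformly convex one, and that its Walsh coefficients of degree less than $k$ vanish. The heat smoothing conjecture \cite{MN, EI} predicts that $\|\Delta F\|_{L^2} \ge c_X k \, \|F\|_{L^2}$. To construct base graphs, only functions which are invariant under a code are needed. We now see that the inequality fails for them by a power of $N$.

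\begin{corollary} \label{Heat}
In the situation of theorem \ref{Codes}, assume that the non-zero elements of $\Code^{\perp}$ also have weight at least $\delta N$. Then the following assertions hold, with $c_{\delta}, C_{\delta} > 0$ independent of $N$:
\begin{itemize}
\item[$1.$] $\gamma(Q,g;\ell^2) \le 1/(2\delta)$, while $\gamma(Q,g;X_K) \ge c_{\delta} N^{2\eta}$.
\item[$2.$] There is a non-zero $\Code$-invariant function $F: \F_2^N \to X_K$, whose Walsh coefficients of degree less than $\delta N$ vanish, such that
$$\|\Delta F\|_{L^2} \le C_{\delta} N^{1-\eta} \, \|F\|_{L^2}.$$
\end{itemize}
\end{corollary}

\emph{Proof}. The Walsh spectrum of a $\Code$-invariant function lies in $\Code^{\perp}$, so the Hilbertian bound follows from Parseval's identity. The Hamming ball of radius $\delta N/3$ is mapped injectively into $Q$. For large $N$, it is at least twice as large as the ball of radius $\delta N/4$. Thus at least half of the pairs in $Q$ satisfy $d(x,y) \ge \delta N/4$, and the map of theorem \ref{Codes} satisfies
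$$\E_{x,y} \|f(x) - f(y)\|^2 \ge c_{\delta} N^{2\eta}.$$
Since $f$ is $1$-Lipschitz, the first assertion follows. For the second one, take $F = f \circ \pi - \E f$. Then $\|F\|_{L^2} \ge \frac12 \sqrt{c_{\delta}} \, N^{\eta}$, while $\|\Delta F\| \le N/2$ at every point. $\blacksquare$

\begin{remark}
\emph{Such codes exist for a small fixed $\delta$ and all large $N$. A random subspace of dimension $\lfloor N/2 \rfloor$ has both properties, by the union bound. The same map $f$ shows that no regular graph on $Q$ whose edges have $d$-length $o(N^{\eta})$ has bounded Poincar\'e constant for $X_K$. Some power of $N$ is therefore necessary in the number of steps of the random walk used in \cite{MN}.}
\end{remark}

We close with two comments on the scope of theorem \ref{Random}.
\begin{itemize}
\item[$(\textrm{a})$] For $G = \F_2^m$ the range of $N$ can be enlarged. Let $\varepsilon > 0$ and $N \ge m$ with $\log N \le m^{1/2 - \varepsilon}$. With probability at least $1 - 2^{-m/2}$, every non-zero element of $\ker \pi$ has weight at least $\lfloor m/(2 \log_2 N) \rfloor$. Take $R = \lceil \log m \rceil$ and $\Lambda = \lceil 2Rm^{1/b} \rceil$. By remark \ref{Size}, $t \log N = o(m)$ provided $b$ is large enough, and large values of $b$ are allowed when $K$ is close to $2$. Proposition \ref{Embedding} then gives a uniformly convex space, depending only on $\varepsilon$, for which $\gamma \ge c \log m$. We do not know whether the Poincar\'e constants can be unbounded for every choice of $N = |G|^{o(1)}$.
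\item[$(\textrm{b})$] The Poincar\'e constant is defined in the same way for non-abelian groups, and it does not increase when passing to a quotient. Hence the Alon-Roichman theorem also fails in $X_K$ for any sequence of finite groups with $|G| \to \infty$ whose abelianizations satisfy $\log |G/[G,G]| \ge (\log |G|)^{\varepsilon}$ for a fixed $\varepsilon > 0$. Our proof does not cover perfect groups, and we leave open whether it fails for every sequence of finite groups.
\end{itemize}

\end{document}
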